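# The spectral gap for covers of semisimple groups: the archimedean bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Brylinski–Deligne covers of simply connected groups over number fields. We prove that, at the archimedean places, no genuine automorphic representation is less tempered than the exponent of the theta series allows. This determines the bottom of the non-congruence spectrum of $\mathrm{SL}_r(\mathfrak o_F)$, and gives a "3/16 theorem" for double covers of arithmetic hyperbolic manifolds. The proof counts the conjugacy classes whose commutator character is trivial.

MSC: 11F72, 11F70, 22E40.

## 1. Introduction

**Motivation.** The least tempered automorphic representation of a semisimple group is the trivial one, whose exponent is the half-sum $\rho$ of the positive roots. On a cover of degree $n$ attached to a quadratic form $Q$, this role should pass to the theta representations [KP]. Their exponent is
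$$\tilde\rho=\frac12\sum_{\alpha>0}\frac{\alpha}{n_\alpha},\qquad n_\alpha=\frac{n}{\gcd(n,Q(\alpha^\vee))}.$$
Indeed, the conjectural Shimura correspondence (see [GGW]) lifts genuine automorphic representations to a linear group with roots $\alpha/n_\alpha$. It therefore predicts that no genuine exponent exceeds $\tilde\rho$. We prove this prediction at the archimedean places.

At an unramified finite place the question can be approached locally, through Hecke algebra isomorphisms [Sa]. At a complex place the cover splits, so local arguments cannot distinguish genuine representations from the others.

The correspondence is due to Flicker [Fl1] for $\mathrm{GL}_2$. For $\mathrm{GL}_r$ it was studied by Flicker–Kazhdan [FK] and Mezo [Me], under restrictions on the local components or on $n$. For the double cover of $\mathrm{Sp}_{2r}$ see [GI, Li3]. Recent constructions for general covers, such as [LZ], are local. For a general group we know of no earlier archimedean bound beyond those given by unitarity [Oh] and by restriction to subgroups [BS].

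**The bound.** Let $G$ be semisimple and simply connected over a number field $F$, and let $\tilde G$ be a Brylinski–Deligne cover of $G(\mathbb A)$. Our main result, Theorem 6.2.1, reads
$$\|R(\phi)\|\le\int_{G_\infty}\psi(g)\,\varphi_{\tilde\rho}(g)\,dg ,$$
where

- $R$ is the representation on the whole genuine part of $L^2(G(F)\backslash\tilde G)$;
- $\phi$ is a test function at the archimedean places;
- $\psi$ is any bi-$K_\infty$-invariant majorant of $|\phi|$;
- $\varphi_{\tilde\rho}$ is the spherical function with parameter $\tilde\rho$.

There is no hypothesis on the level, on $n$ or on the $F$-rank. If all $n_\alpha$ equal $n\ge2$, the $K_\infty$-finite matrix coefficients lie in $L^p$ for every $p>2n/(n-1)$, whatever the rank. For comparison, unitarity gives only $p>2(r-1)$ for non-trivial representations of $\mathrm{SL}_r(\mathbb C)$, $r\geq3$.

**Non-congruence subgroups.** Let $X$ be the symmetric space of $G_\infty$. The bottom of its spectrum is $|\rho|^2$. We obtain two consequences (§6.3).

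- Let $\Gamma\subset\mathrm{SL}_r(\mathfrak o_F)$ have finite index, with $r\ge3$ and $F$ totally imaginary. The spectrum of $\Gamma\backslash X$ that does not come from the congruence closure of $\Gamma$ lies in $[\frac34|\rho|^2,\infty)$. The constant is optimal.
- Every sufficiently deep congruence hyperbolic manifold of dimension $d\ge3$ has a double cover whose new spectrum is at least $\frac14\big((d-1)^2-\lfloor d/2\rfloor^2\big)$. For odd $d$ this is $\frac3{16}(d-1)^2$.

**Good elements.** The starting point is the mechanism of Li's fine geometric expansion [Li1, §§2.6, 6.2]. After descent to the centralizer of $\gamma$, the cover leaves behind only the automorphic character $[\cdot,\gamma]$. A regular class contributes only if this character is trivial, that is, if $\gamma$ is good in the sense of [FK, Li1].

We use this as a sparseness principle. We first let the adjoint group act on the cover, as in [Li2]. Goodness then forces the fundamental weights of $\gamma$ to be $n_\alpha$-th powers in their fields of definition, up to roots of unity. Consequently there are $O(e^{\tilde\rho(Z)})$ good stable classes of size $Z$, instead of $O(e^{\rho(Z)})$. Bounding the surviving terms in absolute value already gives the sharp exponent, so no transfer is needed.

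Three further tools are borrowed. Flicker's regular functions [Fl2] remove the singular classes. The measures of [FLN] express the mass of a stable class by local densities. A theorem of Cluckers–Glazer–Hendel [CGH] bounds these densities uniformly.

**Structure of the article.** Section 2 concerns covers, and §3 the majorization of representations. Section 4 contains the reduction theory, which is needed only for isotropic groups. In §5 we count good classes and bound their masses. The theorem and its consequences are proved in §6.

**Conventions.** We write $G_\infty=G(F\otimes\mathbb R)$, $\bar G$ for the adjoint group, and $[H]=H(F)\backslash H(\mathbb A)$. A semisimple element $\gamma$ is *very regular* if the numbers $\alpha(\gamma)$, for $\alpha$ a root, are pairwise distinct and different from $1$. Its centralizer in $G$ is then a maximal torus $T$, and its stabilizer in $\bar G$ is the image $\bar T$ of $T$. We fix a height $\|\cdot\|\geq1$ on the adelic groups, using the adjoint representation.

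## 2. Covers

### 2.1. Generalities

Suppose that $F$ contains the group $\mu_n$ of $n$-th roots of unity, which we embed in $\mathbb C^\times$. Let $Q$ be an integral quadratic form on the coroot lattice, invariant under the Weyl group $W$ and under Galois. Its bilinear form satisfies
$$B(y,\alpha^\vee)=Q(\alpha^\vee)\langle\alpha,y\rangle.\tag{1}$$
Brylinski and Deligne [BD] attach to $Q$ a central extension $\mathbf E$ of $G$ by $\mathbf K_2$. The Hilbert symbols turn it into a cover
$$1\to\mu_n\to\tilde G\to G(\mathbb A)\to1 .$$
This cover splits over $G(F)$. It also has a conjugation-invariant splitting over unipotent subgroups, and the two splittings agree on rational points [Li1, §§2.2, 3.3, 3.5].

Let $\tilde G_\infty$ and $\tilde G_f$ be the preimages of $G_\infty$ and $G(\mathbb A_f)$. We give $\mu_n$ total mass $1$. A function is *genuine* if it transforms under $\mu_n$ by the inclusion, and *anti-genuine* if it transforms by the inverse. Test functions are anti-genuine, continuous and compactly supported. The operator $R(f)$ has kernel $\sum_{\gamma\in G(F)}f(x^{-1}\gamma y)$.

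A *level* is a compact open subgroup $K=\prod_{v<\infty}K_v$ with a continuous splitting, the canonical one at almost all $v$. We denote its anti-genuine idempotent by $e_K$. Vectors fixed by some level are dense.

### 2.2. The action of the adjoint group

The extension $\mathbf E$ is determined by $Q$ and has no non-trivial automorphisms. Hence $\bar G$ acts on it, extending conjugation [BD, §§4, 7].

For almost all $v$, the group $G(\mathfrak o_v)$ has no non-trivial homomorphism to $\mu_n$, so $\bar G(\mathfrak o_v)$ preserves its lift. Thus $\bar G(\mathbb A)$ acts continuously on $\tilde G$. The subgroup $\bar G(F)$ preserves the lift of $G(F)$, because this lift is the image of $\mathbf E(F)$. We write the action as conjugation.

**Lemma 2.2.1** (cf. [BD, §4]). *Let $k\supset F$ be a field, $T\subset G_k$ a maximal torus, and $y:\mathbb G_m\to\bar T$ a cocharacter defined over $k$. Put $b_y=B(y,\cdot)\in X^*(T)$. For $u\in k^\times$, the element $y(u)$ acts on the fibre of $\mathbf E(k)$ above $t\in T(k)$ by the symbol $\{u,b_y(t)\}^{\pm1}$.*

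*Proof.* The action is given by a section of $\mathbf K_2$ on $\mathbb G_m\times T$, which is trivial for $u=1$ and for $t=1$. The Gersten resolution and Milnor's description of $K_2$ of a rational function field give
$$H^0(\mathbb G_m\times T,\mathbf K_2)=H^0(T,\mathbf K_2)\oplus\{u,\mathcal O(T)^\times\}.$$
Our section is therefore $\{u,g\}$ for a unique unit $g$, and $g(1)=1$. So $g$ is a character.

To identify $g$ we may extend scalars and split $T$. Replacing $y$ by $Ny$ replaces $g$ by $g^N$. Choose $N\geq 1$ such that $Ny$ lifts to $T$. The commutator formula for split tori [BD, 3.14] gives $g^N=b_{Ny}^{\pm1}$. Since $X^*(T)$ is torsion-free, $g=b_y^{\pm1}$. ∎

### 2.3. Regular functions

Let $w\nmid n$ be a finite place, of residue characteristic $p$, at which $G$ splits. Let $I\subset G(F_w)$ be a pro-$p$ Iwahori subgroup. Every pro-$p$ subgroup has a unique lift, so these lifts are compatible with inclusion and conjugation.

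**Lemma 2.3.1** (cf. [Fl2]). *The algebra of $I$-bi-invariant test functions contains a right invertible element $t$, all of whose powers $t^{*j}$, $j\ge1$, are supported above very regular elements.*

*Proof.* Let $T_0$ be a split maximal torus adapted to $I$, and $T_0^c$ its maximal compact subgroup. For $\tilde x$ above the normalizer of $T_0$, put $t_{\tilde x}=e_I*\delta_{\tilde x}*e_I$. If the lengths of $x$ and $y$ add, then $I=(I\cap x^{-1}Ix)(I\cap yIy^{-1})$. Hence $t_{\tilde x}t_{\tilde y}=t_{\tilde x\tilde y}$.

Elements of length zero lie in $T_0^c$ and give invertible operators. If $s$ has length one, then $I\cap s^{-1}Is$ has index $q_w$ in $I$. For $u\in I$ outside this subgroup, $sus^{-1}\in IsT_0^cI$. Therefore
$$t_{\tilde s}\,t_{\tilde s^{-1}}=q_w^{-1}e_I+q_w^{-1}t_{\tilde s}\sum t_{\tilde h},$$
with $q_w-1$ elements $\tilde h$ above $T_0^c$. It follows that every $t_{\tilde x}$ is right invertible.

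Choose $a\in T_0(F_w)$ such that the $|\alpha(a)|$ are pairwise distinct and different from $1$, and put $t=t_{\tilde a}$. Then $t^{*j}=t_{\tilde a^j}$. If $g\in Ia^jI$, then $g^m\in Ia^{jm}I$ for all $m\ge1$. Apply the spectral radius formula in the exterior powers of $\mathfrak g$. It shows that the eigenvalues of $\mathrm{Ad}\,g$ and $\mathrm{Ad}\,a^j$ have the same absolute values. So $g$ is very regular. ∎

## 3. Majorization

### 3.1. Bounded representations

Fix an Iwasawa decomposition of $G_\infty$, with maximal compact subgroup $K_\infty$, split part $\mathfrak a$, closed chamber $\mathfrak a^+$ and projection $H:G_\infty\to\mathfrak a$. For $\nu\in\mathfrak a^*$ put
$$\varphi_\nu(g)=\int_{K_\infty}e^{(\nu+\rho)(H(kg))}dk,\qquad \hat\psi(\nu)=\int_{G_\infty}\psi\,\varphi_\nu .$$
The function $\varphi_\nu$ is convex and Weyl-invariant in $\nu$.

The roots of the complexified Lie algebra of $G_\infty$ consist of one copy of the roots of $G$ for each embedding $F\to\mathbb C$. We define $\tilde\rho$ using these roots, ordered compatibly with $\mathfrak a^+$, and restrict it to $\mathfrak a$. Applying the simple reflections shows that
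$$\tilde\rho=\sum_i\varpi_i/n_i,\tag{2}$$
where the $\varpi_i$ are the fundamental weights and $n_i=n_{\alpha_i}$. Note that $-\tilde\rho$ is conjugate to $\tilde\rho$ under the Weyl group of $\mathfrak a$.

**Definition 3.1.1** (cf. [CHH]). A genuine unitary representation $\sigma$ of $\tilde G_\infty$ is *$\nu$-bounded* if
$$\|\sigma(\phi)\|\le\hat\psi(\nu)$$
for every test function $\phi$ and every bi-$K_\infty$-invariant $\psi\in C_c(G_\infty)$ with $|\phi|\le\psi$.

The definition does not depend on the choice of $K_\infty$. It applies equally to Levi subgroups, and it is stable under direct integrals.

### 3.2. Parabolic induction

Let $P=MN$ be a parabolic $F$-subgroup. The derived group $M'$ of $M$ is simply connected, and its cover is attached to the restriction of $Q$. Let $R^{M'}$ and $\tilde\rho_M$ be the corresponding objects. Let $R_P$ be the representation on the genuine part of $L^2(N(\mathbb A)M(F)\backslash\tilde G)$.

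**Lemma 3.2.1.** *If $R^{M'}$ is $\tilde\rho_M$-bounded, then $R_P$ is $\tilde\rho$-bounded.*

*Proof.* We may assume that $P_\infty$ is standard and that $M_\infty$ is stable under the Cartan involution. Then $M_\infty=K_MA_MM'_\infty$, where $K_M=K_\infty\cap M_\infty$ and $A_M$ is the connected split centre.

Let $\sigma$ be the genuine part of $L^2(M(F)\backslash\tilde M)$. Its restriction to $\tilde M'_\infty$ is a direct integral of conjugates of $R^{M'}$, so it is $\tilde\rho_M$-bounded. Decompose a test function on $\tilde M_\infty$ along the cosets $kzM'_\infty$, with $k\in K_M$ and $z\in A_M$. A bi-invariant majorant remains bi-invariant on each coset, and $k,z$ act unitarily. So $\sigma$ is $\tilde\rho_M$-bounded, with $\tilde\rho_M$ extended by zero on the centre.

As a representation of $\tilde G_\infty$, $R_P$ is a multiple of the representation induced from $\sigma$. In the compact picture, $\phi$ acts with operator-valued kernel $\sigma(\phi_{k,k'})$, where
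$$\phi_{k,k'}(m)=\delta_P(m)^{1/2}\int_{N_\infty}\phi(k^{-1}muk')\,du .$$
These functions are majorized by the constant term of $\psi$. Hence $\|R_P(\phi)\|\le\hat\psi(\tilde\rho_M)$.

Finally, $\tilde\rho_M$ is the mean of $\tilde\rho$ and of the Weyl conjugate obtained by reversing the roots of $N$. Convexity gives $\varphi_{\tilde\rho_M}\le\varphi_{\tilde\rho}$. ∎

### 3.3. Convolution powers

Let $\mathsf a(g)$ and $\mathsf j(g)$ in $\mathfrak a^+$ be the Cartan and Jordan projections of $g$. Put $\Xi=\varphi_0$.

**Lemma 3.3.1.** *Let $\psi\in C_c(G_\infty)$ be non-negative, non-zero and bi-invariant, and put $\Lambda=\hat\psi(\tilde\rho)$. On the support of $\psi^{*k}$ we have $|\mathsf j(g)|\le|\mathsf a(g)|\ll k$. Moreover, uniformly in $k\ge1$,*
$$\psi^{*k}(g)\ll\Lambda^k\,e^{-\tilde\rho(\mathsf j(g))}\,\Xi(g).$$

*Proof.* The first assertion is the triangle inequality. The positive function $E(g)=e^{(\rho+\tilde\rho)(H(g))}$ satisfies $E*\psi=\Lambda E$. Since $\psi\ll E$, we get $\psi^{*k}\ll\Lambda^kE$.

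Evaluate this at the antidominant representative of $K_\infty gK_\infty$. We obtain
$$\psi^{*k}(g)\ll\Lambda^ke^{-(\rho+\tilde\rho)(\mathsf a(g))}.$$
Now $e^{-\rho(\mathsf a(g))}\le\Xi(g)$. Also $\varpi_i(\mathsf j(g))\le\varpi_i(\mathsf a(g))$, because a spectral radius is at most a norm. We conclude by (2). ∎

## 4. Reduction theory

The arguments of this section are variants of those in [Ar].

### 4.1. Degrees

Here the ambient group may be $G$ or $\bar G$. Fix a minimal parabolic $F$-subgroup $P_0$, with split space $\mathfrak a_0$ and simple roots $\Delta_0$. Fix a Siegel set $\mathfrak S$ that covers the automorphic quotient and whose $P_0(\mathbb A)^1$-component covers $P_0(F)\backslash P_0(\mathbb A)^1$.

Each $x\in\mathfrak S$ has a split component $a_x$, with logarithm $h(x)\in\mathfrak a_0$. The numbers $\alpha(h(x))$, $\alpha\in\Delta_0$, are bounded below, and $a_x^{-1}x$ stays in a fixed compact set.

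For $\alpha\in\Delta_0$, let $P_\alpha$ be the corresponding maximal parabolic subgroup, and $2\rho_\alpha$ the sum of the roots in its radical. For any maximal parabolic $F$-subgroup $P$, choose a rational generator $e_P$ of the top exterior power of its nilradical $\mathfrak n_P$. Using a fixed adelic norm, put
$$d_P(x)=-\log\|\mathrm{Ad}(x)^{-1}e_P\| .$$
For $\gamma$ rational and $p\in P(\mathbb A)$ we have
$$d_P(\gamma x)=d_{\gamma^{-1}P\gamma}(x),\qquad d_P(px)=d_P(x)+\log\delta_P(p),\qquad |d_P(xg)-d_P(x)|\ll1+\log\|g\|.\tag{3}$$

**Lemma 4.1.1.** *For $x\in\mathfrak S$ we have $d_{P_\alpha}(x)=2\rho_\alpha(h(x))+O(1)$. For every rational conjugate $P\ne P_\alpha$ of $P_\alpha$,*
$$d_P(x)\le d_{P_\alpha}(x)-\alpha(h(x))+O(1).$$

*Proof.* We may replace $x$ by $a_x$, and the first assertion follows. In the representation generated by $e_{P_\alpha}$, every weight other than that of this line has the form $2\rho_\alpha-\alpha-\beta$, where $\beta$ is a non-negative combination of simple roots. The vector $e_P$ has a non-zero rational component of such a weight. The adelic norm of a non-zero rational vector is bounded below, which gives the inequality. ∎

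### 4.2. Truncation

Define $h_*\in\mathfrak a_0$ by $\alpha(h_*)=1$ for all $\alpha\in\Delta_0$. Put $w_P=2\rho_\alpha(h_*)$ when $P$ is conjugate to $P_\alpha$. For $\tau\ge1$ let
$$\mathfrak X_\tau=\{x\in\bar G(\mathbb A): d_P(x)\le\tau w_P\text{ for all maximal }P\}.$$
These sets are left $\bar G(F)$-invariant and exhaust $\bar G(\mathbb A)$. On $\mathfrak S\cap\mathfrak X_\tau$ we have $|h(x)|\ll\tau$, so they are relatively compact modulo $\bar G(F)$. Put $r_0=\dim\mathfrak a_0$.

**Lemma 4.2.1.** *For every compact $C\subset G(\mathbb A)$,*
$$\int_{\bar G(F)\backslash\mathfrak X_\tau}\#\{\gamma\in G(F):x^{-1}\gamma x\in C\}\,dx\ll_C\tau^{r_0}.$$

*Proof.* For $x\in\mathfrak S$, consider the set of $y\in\mathfrak S$ with $|h(y)-h(x)|\le1$. It has volume $\gg\delta_{P_0}(a_x)^{-1}$ and lies in $a_xC_1$ for a fixed compact $C_1$. Its translates by the elements $\gamma$ being counted lie in $a_xC_2$ for a fixed compact $C_2$. They overlap with bounded multiplicity, by the Siegel property.

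The integrand is therefore $O(\delta_{P_0}(a_x))$. This cancels the Jacobian on $\mathfrak S$, and leaves the volume of a ball of radius $O(\tau)$ in $\mathfrak a_0$. ∎

For a torus $\bar T$, we give $\bar T(\mathbb A)/\bar T(\mathbb A)^1$ the Lebesgue measure in the coordinates $\log|\chi|$, where $\chi$ runs through a basis of the rational characters.

**Lemma 4.2.2.** *There is a constant $c_0$ with the following property. Let $\gamma\in G(F)$ be very regular, let $x\in\bar G(\mathbb A)$, and let $\tau\ge c_0(1+\log\|x^{-1}\gamma x\|)$. Then*
$$\{t\in\bar T(\mathbb A):tx\in\mathfrak X_\tau\}$$
*is stable under $\bar T(\mathbb A)^1$, and its image modulo this group has measure $O(\tau^{r_0})$.*

*Proof.* We first show that if $x\notin\mathfrak X_\tau$, then a defining inequality fails for some $P$ containing $\gamma$. After a rational conjugation we may assume $x\in\mathfrak S$. Choose $P$ maximizing $d_P(x)/w_P$, which is possible by Northcott's theorem. The maximum exceeds $\tau$. Say that $P$ is conjugate to $P_\alpha$, and put
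$$s=\max_{\beta\in\Delta_0}\frac{2\rho_\beta(h(x))}{2\rho_\beta(h_*)} .$$
By Lemma 4.1.1, $s\ge\tau-O(1)$, and the ratio for $\beta=\alpha$ is $s-O(1)$. Thus
$$sh_*-h(x)=\sum_\beta c_\beta\beta^\vee,\qquad c_\beta\ge0,\quad c_\alpha=O(1).$$
Since $\langle\alpha,\beta^\vee\rangle\le0$ for $\beta\ne\alpha$, we get $\alpha(h(x))\ge\tau-O(1)$.

Every conjugate of $P_\alpha$ other than itself therefore has degree at most $d_{P_\alpha}(x)-\tau+O(1)$. For large $c_0$ this forces $P=P_\alpha$. By (3),
$$d_{\gamma^{-1}P\gamma}(x)\ge d_P(x)-O(1+\log\|x^{-1}\gamma x\|).$$
So $\gamma^{-1}P\gamma=P$, that is, $\gamma\in P$.

The same argument applies to $tx$. A parabolic subgroup containing $\gamma$ contains $\bar T$. Our set is therefore defined by the inequalities
$$\log\delta_P(t)\le\tau w_P-d_P(x),\qquad P\supset\bar T.\tag{4}$$
This proves the invariance.

For the measure, we may translate and conjugate so that $x\in\mathfrak S\cap\mathfrak X_\tau$. Then $\log\|x\|\ll\tau$, and hence $\log\|\gamma\|\ll\tau$. As $\gamma$ is very regular, $\mathfrak n_P$ is the kernel of $p(\mathrm{Ad}\,\gamma)$ for a monic rational factor $p$ of the characteristic polynomial of $\mathrm{Ad}\,\gamma$. Gelfond's inequality and Cramer's rule give $\log\|e_P\|\ll\tau$. So the right side of (4) is at most $O(\tau)$.

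The rational characters $\det(\cdot\,|\mathfrak n_P)$, for $P\supset\bar T$, form a set stable under inversion. They generate a subgroup of finite index in the group of all rational characters. The bound follows. ∎

### 4.3. The essential norm

**Lemma 4.3.1.** *Suppose that $R_P$ is $\tilde\rho$-bounded for all maximal $P$. Let $\phi$ be self-adjoint, with bi-invariant majorant $\psi$, and let $K$ be a level. Then $A=R(\phi\otimes e_K)$ has essential norm at most $\hat\psi(\tilde\rho)$.*

*Proof.* We work on $G$. Fix $\alpha\in\Delta_0$ and write $P=P_\alpha=MN$. Let $\mathfrak S_\alpha(\ell)$ be the part of $\mathfrak S$ where $\alpha(h(x))\ge\ell$, and let $Y$ be its image in $P(F)\backslash G(\mathbb A)$. The set $Y$ is stable under $N(\mathbb A)$. Let $C$ be a compact neighbourhood of $1$ and of the support of $\phi\otimes e_K$.

For large $\ell$, the set $YC$ injects into $[G]$. Indeed, suppose $\gamma x\in x'CC^{-1}$ with $x,x'\in\mathfrak S_\alpha(\ell)$ and $\gamma\notin P(F)$. Then (3) and Lemma 4.1.1 give $d_P(x')\le d_P(x)-\ell+O_C(1)$, and also the same inequality with $x$ and $x'$ exchanged. This is impossible for large $\ell$.

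Represent $[N]$ inside $\omega\times N_f$, where $\omega\subset N_\infty$ is compact and $N_f$ is a small compact open subgroup. Choose $N_f$ so small that $x^{-1}N_fx$, lifted by the unipotent splitting, lies in the lift of $K$ for all $x\in\mathfrak S$. On $\mathfrak S_\alpha(\ell)$, the sets $x^{-1}\omega x$ tend uniformly to $1$ as $\ell\to\infty$.

Let $u$ be a genuine $K$-fixed $L^2$ function, and let $u_P$ denote its constant term. Uniform continuity of $\phi$ gives, on $Y$,
$$|Au-(Au)_P|(x)\le o(1)\int_C|u(xz)|\,dz .$$
On $Y$ we also have $(Au)_P=R_P(\phi)(1_{YC}u_P)$. By the injectivity above, $\|1_{YC}u_P\|\le\|u\|$. Hence
$$\|Au\|_{L^2(Y)}\le(\hat\psi(\tilde\rho)+o(1))\|u\| .$$

The sets $Y$, for $\alpha\in\Delta_0$, cover $[G]$ outside a relatively compact set. Followed by restriction to that set, $A$ is Hilbert–Schmidt. So the essential norm of $A$ is at most $\sqrt{r_0}\,\hat\psi(\tilde\rho)$.

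Apply this to $\phi^{*k}$ and $\psi^{*k}$, take $k$-th roots, and let $k\to\infty$. Since $A$ is self-adjoint, the lemma follows. ∎

## 5. Good elements

### 5.1. The commutator character

Let $\gamma\in G(F)\subset\tilde G$ be very regular. For $t\in\bar T(\mathbb A)$ write
$$t^{-1}\gamma t=\omega_\gamma(t)\,\gamma\quad\text{in }\tilde G .$$
By §2.2, $\omega_\gamma:\bar T(\mathbb A)\to\mu_n$ is a continuous character, trivial on $\bar T(F)$. It extends the commutator character of [Li1].

**Definition 5.1.1.** We call $\gamma$ *$\bar G$-good* if $\omega_\gamma=1$.

It suffices that $\omega_\gamma$ be trivial on $\bar T(\mathbb A)^1$, because the quotient by this group is connected.

The passage to $\bar G$ is essential. On the double cover of $\mathrm{SL}_2$ every element is good in the usual sense, whereas $\bar G$-goodness forces $\mathrm{tr}\,\gamma+2$ or $\mathrm{tr}\,\gamma-2$ to be a square.

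Let $\Delta$ be the set of vertices of the absolute Dynkin diagram of $G$. For $i\in\Delta$ put $\Omega_i=W\varpi_i\subset X^*(T)$. The Galois group permutes these orbits through its action on $\Delta$. Let $F_\chi$ be the field of definition of a character $\chi$.

**Proposition 5.1.2.** *If $\gamma$ is $\bar G$-good and $\chi\in\Omega_i$, there is $\beta_\chi\in F_\chi$ with*
$$\beta_\chi^{\,n}=\chi(\gamma)^{n/n_i}.$$

*Proof.* Write $\chi=s\varpi_i$ with $s\in W$. Let $y=s\varpi_i^\vee$ be the corresponding conjugate of a fundamental coweight. It is a cocharacter of $\bar T$ defined over $F_\chi$. Put $Q_i=Q(\alpha_i^\vee)$. By (1), $b_y=Q_i\chi$.

Consider a finite place of $F_\chi$ whose completion equals $F_v$, where $v$ is the place of $F$ below it. Then $y$ is defined over $F_v$. Lemma 2.2.1 gives
$$1=\omega_\gamma(y(u))=(u,\chi(\gamma)^{Q_i})_v^{\pm1}\qquad\text{for all }u\in F_v^\times .$$
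So $\chi(\gamma)^{Q_i}$ is an $n$-th power at this place.

Such places have density one in $F_\chi$. By Kummer theory and Chebotarev's theorem, $\chi(\gamma)^{Q_i}\in F_\chi^{\times n}$. Since $n/n_i=\gcd(n,Q_i)$, Bézout's identity concludes the proof. ∎

### 5.2. Counting

Let $\mathrm{St}:G\to\mathfrak c=G/\!/G$ be the Steinberg map. For $\gamma\in G(F)$, the element $\mathsf j(\gamma)$ depends only on $c=\mathrm{St}(\gamma)$, and we write it $\mathsf j(c)$. Indeed, for each embedding in $\mathbb C$, the number $\varpi_i(\mathsf j(\gamma))$ is the largest of the $\log|\chi(\gamma)|$ with $\chi\in\Omega_i$.

For $m\ge1$, let $\mathcal C_m\subset\mathfrak c(F)$ be the image of the set of $\bar G$-good $\gamma$ such that $m\chi(\gamma)$ is an algebraic integer for all $\chi\in\bigcup_i\Omega_i$.

**Proposition 5.2.1.** *Uniformly in $Z\in\mathfrak a^+$,*
$$\#\{c\in\mathcal C_m:|\mathsf j(c)-Z|\le1\}\ll_m e^{\tilde\rho(Z)} .$$

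*Proof.* Choose $\gamma$ above $c$. Since $\beta_\chi\in F_\chi$, we can choose the $\beta_\chi$ Galois-equivariantly. Put
$$b_i=\sum_{\chi\in\Omega_i}\beta_\chi .$$
Then $b=(b_i)$ is an element of the fixed étale $F$-algebra $\mathcal E$ defined by the Galois set $\Delta$, and $mb$ is integral.

The complex embeddings of $\mathcal E$ correspond to the simple roots occurring in (2). At the embedding indexed by $i$, the absolute value of $b$ is $O(e^{\varpi_i(Z)/n_i})$, and these exponentials are all at least $1$. Counting lattice points in a box, we find $O(e^{\tilde\rho(Z)})$ possibilities for $b$.

It remains to show that $b$ determines $c$ up to boundedly many choices. Work over $\mathbb C$. Conjugate $\gamma$ into a fixed maximal torus $T_0$, and write $\gamma=\eta^n$ with $\eta\in T_0$. Then $\beta_\chi=\zeta_\chi\,\chi(\eta)^{n/n_i}$ with $\zeta_\chi\in\mu_n$. So $\eta$ lies above $b$ for one of the finitely many morphisms
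$$g_\zeta:T_0\to\mathbb A^\Delta,\qquad \eta\mapsto\Big(\sum_{\chi\in\Omega_i}\zeta_\chi\,\chi(\eta)^{n/n_i}\Big)_{i\in\Delta}.$$

Each $g_\zeta$ is proper on complex points. To see this, take a sequence $\eta$ tending to infinity. After passing to a subsequence and changing the chamber, $\log|\eta|$ is dominant and $|\alpha_i(\eta)|\to\infty$ for some $i$. For $\chi\in\Omega_i$ other than $\varpi_i$, the difference $\varpi_i-\chi-\alpha_i$ is a non-negative combination of simple roots. The term $\chi=\varpi_i$ therefore dominates the $i$-th coordinate, which tends to infinity.

The fibres of $g_\zeta$ are thus compact affine varieties, hence finite. A morphism of varieties with finite fibres has fibres of bounded cardinality. ∎

### 5.3. The mass of a stable class

The base $\mathfrak c$ is a form of affine space [St]. Fix gauge forms over $F$ on $G$ and on $\mathfrak c$. For regular semisimple $c$, their quotient is an invariant gauge form $\omega_c$ on the fibre $X_c=\mathrm{St}^{-1}(c)$. Following [FLN], put
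$$\theta_v(c,h)=\int_{X_c(F_v)}h\,|\omega_c|_v .$$
Let $D$ be the Weyl discriminant. By the Weyl integration formula, $\theta_v(c,h)$ is the sum of the normalized orbital integrals $|D(\gamma)|_v^{1/2}O_\gamma(h)$ over the classes in $X_c(F_v)$, up to constants depending on the conjugacy class of the torus.

We use the following known bounds, all uniform in $c$.

**(a)** For some $N$, the quantity $\theta_\infty\big(c,\ \Xi\,(1+|\mathsf a|)^{-N}\big)$ is bounded [HC1].

**(b)** For a fixed finite place $v$ and a fixed $h\in C_c^\infty(G(F_v))$, the quantity $\theta_v(c,h)$ is bounded [HC2].

**(c)** The product $\prod_{v\mid p}\theta_v(c,1_{G(\mathfrak o_v)})$ is bounded uniformly in all large primes $p$.

Assertion (c) comes from [CGH, Theorem A]. Let $X\to Y$ be a dominant morphism of $\mathbb Z$-schemes of finite type, with $X_{\mathbb Q}$ and $Y_{\mathbb Q}$ smooth and geometrically irreducible. Suppose that over $\mathbb Q$ it is flat, with reduced fibres having rational singularities. The theorem states that its fibres over $\mathbb Z/p^k$ have $O(p^{k(\dim X_{\mathbb Q}-\dim Y_{\mathbb Q})})$ points, uniformly in large $p$, in $k$ and in the fibre.

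We apply this to $\mathrm{Res}_{F/\mathbb Q}\mathrm{St}$ and let $k\to\infty$. The hypotheses hold: $\mathrm{St}$ is flat, its geometric fibres are reduced homogeneous bundles of unipotent varieties [St], and unipotent varieties have rational singularities [He].

**Proposition 5.3.1.** *Let $C\subset G(\mathbb A_f)$ be compact, let $h_\infty\ge0$ be a function on $G_\infty$, and put $h=h_\infty\otimes1_C$. With Tamagawa measures, for very regular $c\in\mathfrak c(F)$,*
$$\sum_{\gamma\in X_c(F)/\bar G(F)}\mathrm{vol}\big(\bar T(F)\backslash\bar T(\mathbb A)^1\big)\int_{\bar T(\mathbb A)\backslash\bar G(\mathbb A)}h(x^{-1}\gamma x)\,dx\ \ll_{C,\varepsilon}\ e^{\varepsilon|\mathsf j(c)|}\,\theta_\infty(c,h_\infty).$$

*Proof.* We may assume that the left side is non-zero, and that $C=\prod C_v$ is open. Let $S$ be a fixed large set of rational primes, with $C_v=G(\mathfrak o_v)$ away from $S$.

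The tori $\bar T$ that occur are all isomorphic. Let $L(s)=\prod L_v(s)$ be the Artin $L$-function of $X^*(\bar T)$, and $L^*$ its leading coefficient at $s=1$. The quotient of the Tamagawa measures of $\bar G$ and $\bar T$ is
$$L^*\,|\omega_c|_\infty\prod_{v<\infty}L_v(1)^{-1}|\omega_c|_v .$$
Ono's theorem [On] states that
$$\mathrm{vol}\big(\bar T(F)\backslash\bar T(\mathbb A)^1\big)=\frac{|H^1(F,X^*(\bar T))|}{|\ker^1(F,\bar T)|}.$$
The numerator is bounded, since Galois acts through the finite automorphism group of the root system. Each adelic orbit contains at most $|\ker^1(F,\bar T)|$ rational orbits, and distinct adelic orbits are disjoint. The left side of the proposition is therefore
$$\ll L^*\,\theta_\infty(c,h_\infty)\prod_{v<\infty}L_v(1)^{-1}\theta_v(c,1_{C_v}).\tag{5}$$

The non-zero rational number $\mathcal D=N_{F/\mathbb Q}D(c)$ has bounded denominator and size $e^{O(1+|\mathsf j(c)|)}$. Suppose that $v$ lies above a prime outside $S$ that does not divide $\mathcal D$. Then $\bar T$ is unramified at $v$, and the integral model of $X_c$ is smooth. By Lang's theorem, the factor at $v$ in (5) equals
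$$q_v^{-\dim G}\,|G(\mathbb F_{q_v})|=1+O(q_v^{-2}).$$
Each remaining rational prime contributes a bounded factor, by (b) and (c). The divisor bound shows that the whole product is $O(e^{\varepsilon|\mathsf j(c)|})$.

The splitting field of $\bar T$ has bounded degree and is ramified only above $S$ and the primes dividing $\mathcal D$. Its discriminant is thus $e^{O(1+|\mathsf j(c)|)}$. By Artin induction, a bounded power of $L(s)$ is a product of Dedekind zeta functions of subfields, with bounded integer exponents. The Brauer–Siegel theorem gives $L^*\ll e^{\varepsilon|\mathsf j(c)|}$. ∎

## 6. The trace formula and the spectral gap

For a test function $f$ on $\tilde G$, define
$$J^\tau(f)=\int_{\bar G(F)\backslash\mathfrak X_\tau}\ \sum_{\gamma\in G(F)}f(x^{-1}\gamma x)\,dx .$$
The sum is over $G(F)$, while the integral is over the adjoint group.

### 6.1. The geometric side

**Proposition 6.1.1.** *Let $\phi$ be a test function on $\tilde G_\infty$, with non-zero bi-invariant majorant $\psi$, and put $\Lambda=\hat\psi(\tilde\rho)$. Let $h$ be a test function on $\tilde G_f$ whose support is very regular at some fixed place. If $c_1$ is large enough, then for every $\varepsilon>0$ and all $k\geq1$,*
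$$J^{c_1k}(\phi^{*k}\otimes h)\ll_\varepsilon e^{\varepsilon k}\Lambda^k .$$

*Proof.* Put $f=\phi^{*k}\otimes h$ and $\tau=c_1k$. Only very regular $\gamma$ contribute. On the support of $f$ we have $\log\|g\|\ll k$, so Lemma 4.2.2 applies once $c_1$ is large.

Unfolding, the $\bar G(F)$-class of $\gamma$ contributes
$$\int_{\bar T(\mathbb A)\backslash\bar G(\mathbb A)}\Big(f(x^{-1}\gamma x)\int_{[\bar T]}\omega_\gamma(t)^{-1}\,1_{\mathfrak X_\tau}(tx)\,dt\Big)dx .$$
The cut-off in the inner integral is invariant under $\bar T(\mathbb A)^1$. Hence that integral vanishes unless $\gamma$ is $\bar G$-good. In the good case it is
$$O\big(k^{r_0}\,\mathrm{vol}(\bar T(F)\backslash\bar T(\mathbb A)^1)\big).$$

Since $h$ has compact support, every contributing $c=\mathrm{St}(\gamma)$ lies in $\mathcal C_m$ for a fixed $m$. It also satisfies $|\mathsf j(c)|\ll k$. Lemma 3.3.1 and (a) give
$$\theta_\infty(c,\psi^{*k})\ll k^N\Lambda^ke^{-\tilde\rho(\mathsf j(c))}.$$
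By Proposition 5.3.1,
$$J^\tau(f)\ll_\varepsilon e^{\varepsilon k}\Lambda^k\sum_{c\in\mathcal C_m,\ |\mathsf j(c)|\ll k}e^{-\tilde\rho(\mathsf j(c))}.$$
Cover the range of $\mathsf j(c)$ by $O(k^{\dim\mathfrak a})$ unit balls. By Proposition 5.2.1, each ball contributes $O(1)$ to the last sum. ∎

### 6.2. The spectral side

**Theorem 6.2.1.** *For every $F$, $G$, $Q$ and $n$ as in §2.1, the representation $R$ of $\tilde G_\infty$ on the genuine part of $L^2(G(F)\backslash\tilde G)$ is $\tilde\rho$-bounded.*

*Proof.* We argue by induction on $\dim G$; the trivial group is clear. By Lemma 3.2.1, the hypothesis of Lemma 4.3.1 holds.

Let $|\phi_0|\le\psi_0$ be as in Definition 3.1.1, with $\psi_0\neq0$. Put $\phi=\phi_0^**\phi_0$ and $\psi=\psi_0^**\psi_0$. Then $A=R(\phi)$ is non-negative, and
$$\Lambda=\hat\psi(\tilde\rho)=\hat\psi_0(\tilde\rho)^2 .$$
It suffices to prove $\|AR(e_K)\|\le\Lambda$ for every level $K$.

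Choose a place $w\nmid n$ at which $G$ splits and $K_w$ is hyperspecial. Shrink $K_w$ to a pro-$p$ Iwahori subgroup $I$. Take $t$ as in Lemma 2.3.1, and put $h=e_{K^w}\otimes t$. Let $U\subset\bar G(\mathbb A_f)$ be a compact open subgroup that fixes $e_K$, $h$ and the norms defining the $d_P$.

*Step 1: $J^\tau$ is a positive combination of traces.* For a function $u$ on $[\bar G]$, put $u^\sharp(x)=\int_{[G]}u(gx)\,dg$. By uniqueness of the invariant measure, $\int u^\sharp$ is a fixed positive multiple of $\int u$.

If $u$ is right $U$-invariant, then $u^\sharp$ is a function on
$$\bar G(F)\,\mathrm{im}\,G(\mathbb A)\backslash\bar G(\mathbb A)/U .$$
This set is finite. By real approximation it has representatives $x_1=1,x_2,\dots,x_s$ in $\bar G(\mathbb A_f)$.

For a function $f$ write $f_i(y)=f(x_i^{-1}yx_i)$. Put $E_i=R((e_K)_i)$ and $B_i=R(h_i)$. Let $\chi_{i,\tau}$ be multiplication by the function $g\mapsto1_{\mathfrak X_\tau}(gx_i)$. There are constants $a_i>0$ such that, for $k\ge2$ and $j\geq1$,
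$$J^\tau(\phi^{*k}\otimes h^{*j})=\sum_ia_i\,\mathrm{tr}\big(\chi_{i,\tau}A^kB_i^{\,j}\chi_{i,\tau}\big).\tag{6}$$
Each operator in (6) is a product of two Hilbert–Schmidt operators, so its trace is the integral of its continuous kernel over the diagonal. In the same way, Lemma 4.2.1 gives
$$\sum_ia_i\|AE_i\chi_{i,\tau}\|_{HS}^2=J^\tau(\phi^{*2}\otimes e_K)\ll\tau^{r_0}.\tag{7}$$

*Step 2: the top eigenvalue survives.* Suppose that $\lambda=\max_i\|AE_i\|>\Lambda$. By Lemma 4.3.1, the $\lambda$-eigenspaces $V_i$ of the operators $AE_i$ are finite-dimensional and not all zero. The rest of the spectrum of these operators lies in $[0,\lambda']$ for some $0<\lambda'<\lambda$.

The Hecke operators at $w$ commute with $A$. So $B_i$ preserves $V_i$, and it is invertible there by Lemma 2.3.1. The numbers
$$m_j=\sum_ia_i\,\mathrm{tr}(B_i^{\,j}\,|\,V_i)$$
are therefore sums of $j$-th powers of non-zero complex numbers, with positive coefficients. By the Vandermonde determinant, $m_j\ne0$ for some $j\ge1$. Fix such a $j$.

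*Step 3: comparison.* Take $\tau=c_1k$, with $c_1$ given by Proposition 6.1.1 for $h^{*j}$. In (6), separate $V_i$ from its orthogonal complement.

As $k\to\infty$, the operators $\chi_{i,\tau}$ tend strongly to $1$. Hence the spaces $V_i$ contribute $\lambda^k(m_j+o(1))$. By (7), their complements contribute $O(\lambda'^{\,k-2}k^{r_0})$. Thus
$$J^{c_1k}(\phi^{*k}\otimes h^{*j})\sim m_j\lambda^k .$$
By Lemma 2.3.1 and Proposition 6.1.1, the left side is $O(e^{\varepsilon k}\Lambda^k)$ for every $\varepsilon>0$. This contradicts $\lambda>\Lambda$. Since $x_1=1$, we conclude that $\|AR(e_K)\|\le\Lambda$. ∎

### 6.3. Consequences

**Corollary 6.3.1.** *Let $u,u'$ be genuine $L^2$ functions, isotypic under $\tilde K_\infty$ for types of dimensions $d,d'$. For all $g\in\tilde G_\infty$,*
$$|\langle R(g)u,u'\rangle|\le(dd')^2\,\varphi_{\tilde\rho}(g)\,\|u\|\,\|u'\| .$$

*Proof.* Convolve $\delta_g$ on both sides with the idempotents of the two types. The resulting measure is majorized by $(dd')^2$ times the invariant probability measure on $K_\infty gK_\infty$. Apply the theorem to an approximation by continuous functions. ∎

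Suppose now that $G_\infty$ is topologically simply connected. This holds whenever $F$ is totally imaginary. The cover then splits uniquely over $G_\infty$. Let $K$ be a level and $\Gamma=G(F)\cap K$. Comparing the rational splitting with the splitting over $G_\infty K$ gives the *Kubota character* $\kappa:\Gamma\to\mu_n$.

**Corollary 6.3.2.** *The spectrum of the Laplacian on $L^2(\Gamma\backslash X,\kappa)$ lies in $[\,|\rho|^2-|\tilde\rho|^2,\infty)$.*

*Proof.* Up to complex conjugation, this space embeds in the $K_\infty K$-fixed vectors of $R$. The heat kernel $p_t$ is positive, integrable and bi-invariant, so the theorem applies to it by approximation. Hence
$$\|e^{-t\Delta}\|\le\hat p_t(\tilde\rho)=e^{-t(|\rho|^2-|\tilde\rho|^2)} .\qquad∎$$

**Corollary 6.3.3.** *Let $F$ be totally imaginary and $r\ge3$. Let $\Gamma\subset\mathrm{SL}_r(\mathfrak o_F)$ have finite index, and let $\Gamma^c$ be its congruence closure. On the orthogonal complement of $L^2(\Gamma^c\backslash X)$ in $L^2(\Gamma\backslash X)$, the spectrum of the Laplacian lies in $[\frac34|\rho|^2,\infty)$.*

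*Proof.* Take $n=|\mu(F)|$ and $Q(\alpha^\vee)=1$. By [BMS, Ma], for a sufficiently divisible ideal $\mathfrak q$, the group $\Gamma$ contains the kernel of the Kubota character $\kappa$ of $\Gamma(\mathfrak q)$. We may also assume $\Gamma^c=\Gamma\,\Gamma(\mathfrak q)$.

The complement in question then embeds in
$$\bigoplus_{0<e<n}L^2(\Gamma(\mathfrak q)\backslash X,\kappa^e).$$
The character $\kappa^e$ is the Kubota character of the form $eQ$. For that form, $\tilde\rho=\rho/n'$ with $n'=n/\gcd(n,e)\ge2$. Apply Corollary 6.3.2. ∎

**Remark 6.3.4.** For $\mathrm{SL}_r$ over a totally imaginary field, the theta series of [KP] are square-integrable, and their archimedean components are spherical with parameter $\rho/n$. So equality occurs in Theorem 6.2.1. Taking $n=2$ shows that the constant $\frac34$ in Corollary 6.3.3 is attained.

**Corollary 6.3.5.** *Let $d\ge3$, and let $G$ be absolutely almost simple with $G_\infty=\mathrm{Spin}(d,1)\times(\text{compact})$. For every sufficiently deep congruence subgroup $\Gamma$, the manifold $M=\Gamma\backslash\mathbb H^d$ has a connected double cover $M'$ with the following properties.*

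1. *The spectrum of the Laplacian on the odd functions on $M'$ is at least $\frac14\big((d-1)^2-\lfloor d/2\rfloor^2\big)$.*
2. *If $M$ is compact, then $b_i(M')=b_i(M)$ for all $i<\frac12\big(d-1-\lfloor d/2\rfloor\big)$.*

*Both properties persist when $M'$ is pulled back to any congruence cover of $M$.*

*Proof.* The group $G_\infty$ is simply connected. Take $n=2$, and let $Q$ equal $1$ on the short coroots. Let $M'$ be the cover defined by $\kappa$.

In curvature $-1$ we have $\rho=(d-1)/2$, and there are $d-1$ positive roots with non-zero restriction to $\mathfrak a$. If $d$ is odd, they all have $n_\alpha=2$. If $d$ is even, exactly one of them has $n_\alpha=1$. In both cases $\tilde\rho=\frac12\lfloor d/2\rfloor$.

Corollary 6.3.2 gives (1). The bound is positive, so $M'$ is connected.

For $i<\rho$, the only irreducible unitary representation with cohomology in degree $i$ is a Langlands quotient of exponent $\rho-i$ [BW, VI.4]. If it occurs in $L^2(\Gamma\backslash G_\infty,\kappa)$, Corollary 6.3.1 forces $\rho-i\le\tilde\rho$. Matsushima's formula gives (2).

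The last assertion holds because the bounds do not depend on the level. ∎
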